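\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\lra{\longrightarrow}
\def\lr#1{\langle#1\rangle}
\def\wt#1{\widetilde{#1}}
\def\ov#1{\overline{#1}}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\fM{\mathfrak M}
\def\bff{\mathbf f}
\def\nd{\textnormal{d}}
\def\ev{\textnormal{ev}}
\def\id{\textnormal{id}}
\def\reg{\textnormal{reg}}
\def\sing{\textnormal{sing}}

\begin{document}

\title{Wall-Crossing Invariance of\\ Real Gromov-Witten Invariants of Sixfolds}
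\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the primary real Gromov-Witten invariants of symplectic sixfolds
are preserved, in every genus, by Morse modifications of the real locus,
and we determine their behavior under conifold transitions and flops.
In particular, all smooth real quintic threefolds have the same real
Gromov-Witten invariants, whatever the topology of their real loci.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

The smooth complex hypersurfaces of a fixed degree and dimension form a connected family
and so share their \textsf{Gromov-Witten} (or \textsf{GW-}) \textsf{invariants}.
The smooth real hypersurfaces do not form a connected family.
The discriminant cuts their parameter space into chambers,
and the real locus undergoes a Morse modification across each wall.
The real GW-invariants of~\cite{GZ1} are constant on every chamber,
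but their construction does not relate different chambers.
On the other hand, Walcher's mirror symmetry predictions~\cite{Wal} assign
a single collection of numbers to ``the'' real quintic threefold.
This raises the question of whether these invariants depend on the chamber.
In genus~0, they are expressed by Euler classes on the moduli spaces of maps to
the ambient projective space, which do not involve the defining equation;
see \cite{PSW,FK1,OT}.
This argument does not extend to positive genus, where the relevant spaces of sections
no longer form vector bundles.
Furthermore, Welschinger's invariants of real surfaces are known to jump across walls~\cite{BP}.
We answer the question for threefolds in all genera.

A \textsf{real symplectic manifold} $(X,\omega,\phi)$ is a symplectic manifold with
an involution such that $\phi^*\omega\!=\!-\omega$; we write $X^{\phi}$ for its fixed locus.
A \textsf{real bundle pair} $(V,\varphi)$ over $(X,\phi)$ is a complex vector bundle with
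an anti-linear involution covering~$\phi$.
The real GW-invariants depend on the following structure, introduced in~\cite{GZ1}
and broadened in \cite[Definition~A.1]{GI}.

\begin{dfn}\label{orient_dfn}
A \textsf{real orientation} on $(V,\varphi)$ is a choice of
a complex line bundle $L\!\lra\!X$,
a homotopy class of isomorphisms of real bundle pairs
$\Lambda_{\C}^{\textnormal{top}}V\!\approx\!L\!\otimes_{\C}\!\phi^*\ov{L}$,
and a spin structure on $V^{\varphi}\!\oplus\!L^*|_{X^{\phi}}$ for the orientation
that this homotopy class determines.
A real orientation on~$X$ means one on $(TX,\nd\phi)$.
\end{dfn}

Let $P$ be a smooth projective real variety of dimension $r\!+\!3$ and
$\cV\!=\!L_1\!\oplus\!\ldots\!\oplus\!L_r$ be a sum of very ample line bundles defined over~$\R$.
Fix a smooth real bundle pair~$\cV^{\perp}$ over~$P$ with a trivialization of
$\cV\!\oplus\!\cV^{\perp}$.
If $s$ is a real holomorphic section of~$\cV$ transverse to the zero section,
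its zero set~$X_s$ is a real threefold and there is an exact sequence
\begin{equation}\label{CIses_e}
0\lra TX_s\lra TP|_{X_s}\xrightarrow{\ \nabla s\ }\cV|_{X_s}\lra0.
\end{equation}
A real orientation on $TP\!\oplus\!\cV^{\perp}$ thus induces one on every~$X_s$.
By the Lefschetz Theorem, $H_2(X_s;\Z)\!=\!H_2(P;\Z)$.

\begin{thm}\label{CI_thm}
Fix a real orientation on $TP\!\oplus\!\cV^{\perp}$.
For all $g\!\in\!\Z^{\ge0}$, $B\!\in\!H_2(P;\Z)\!-\!\{0\}$, and
$\mu_1,\ldots,\mu_{\ell}\!\in\!H^*(P;\Q)$, the real GW-invariant
$\lr{\mu_1,\ldots,\mu_{\ell}}_{g,B}^{X_s}$ does not depend on~$s$.
\end{thm}

\begin{crl}\label{CY_crl}
Let $\mathbf a$ be $(5)$, $(3,3)$, or $(2,2,2,2)$.
With the real orientations induced from the ambient projective space,
all smooth complete intersection threefolds cut out by real polynomials of multi-degree~$\mathbf a$
have the same descendant real GW-invariants in every genus and every positive degree.
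If $\mathbf a\!=\!(2,2,2,2)$, these invariants vanish in all odd degrees.
\end{crl}

We deduce these statements from a comparison of the different ways of desingularizing
a singular real sixfold.
A three-dimensional hypersurface singularity is terminal if and only if
it is an isolated compound Du Val point~\cite{Reid};
the basic example is the node $z_1^2\!+\!z_2^2\!+\!z_3^2\!+\!z_4^2\!=\!0$.

\begin{dfn}\label{term_dfn}
A \textsf{real terminal sixfold} $(Z,J,\phi)$ consists of
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item a compact connected Hausdorff space~$Z$ and a finite subset $Z_{\sing}$ so that
$Z^{\circ}\!\equiv\!Z\!-\!Z_{\sing}$ is a smooth sixfold with an almost complex structure~$J$,
\item a complex analytic structure on a neighborhood of~$Z_{\sing}$, inducing~$J$,
in which every point of~$Z_{\sing}$ is a terminal hypersurface singularity, and
\item an involution~$\phi$ of $(Z,Z_{\sing})$ which is anti-holomorphic near~$Z_{\sing}$ and
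smooth on~$Z^{\circ}$, with $\phi^*J\!=\!-J$.
\end{enumerate}
\end{dfn}

A \textsf{smoothing} of~$Z$ consists of a real symplectic eightfold $(\cX,\Omega,\Phi)$,
an $\Omega$-tame almost complex structure~$J_{\cX}$ with $\Phi^*J_{\cX}\!=\!-J_{\cX}$,
and a proper $J_{\cX}$-holomorphic map $\pi\!:\cX\!\lra\!\D$ to the unit disk with
$\pi\!\circ\!\Phi\!=\!\ov\pi$ and central fiber $(Z,J,\phi)$.
We require that the critical set of~$\pi$ be~$Z_{\sing}$ and that $J_{\cX}$ be integrable near~it.
For real $t\!\neq\!0$, the fiber $X_t\!\equiv\!\pi^{-1}(t)$ is a compact real symplectic sixfold.
If $Z_{\sing}$ is a single node, the real loci of~$X_t$ and~$X_{-t}$ differ by a Morse modification.
The inclusions into~$\cX$ identify $H_2(X_t;\Z)$ with $H_2(Z;\Z)$, and
parallel transport along~$\R$ provides an equivariant open embedding
$\iota_t\!:Z^{\circ}\!\lra\!X_t$; see Section~\ref{nota_sec}.

A \textsf{small resolution} of~$Z$ consists of a compact real symplectic sixfold~$X$,
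a tame anti-invariant almost complex structure on it, and an equivariant continuous map $X\!\lra\!Z$.
We require that this map be an isomorphism of almost complex manifolds over~$Z^{\circ}$
and a holomorphic resolution with fibers of complex dimension at most~1 over a neighborhood
of~$Z_{\sing}$.
The inclusion of~$Z^{\circ}$ then identifies $H_2(Z^{\circ};\Z)$ with $H_2(X;\Z)$.

For both types of desingularizations, real orientations restrict to~$Z^{\circ}$ and
compactly supported cohomology classes on~$Z^{\circ}$ extend by zero.
We write $A\!\mapsto\!B$ if $B\!\in\!H_2(Z;\Z)$ is the image of $A\!\in\!H_2(Z^{\circ};\Z)$.

\begin{thm}\label{main_thm}
Let $(Z,J,\phi)$ be a real terminal sixfold, $g\!\in\!\Z^{\ge0}$,
$B\!\in\!H_2(Z;\Z)\!-\!\{0\}$, and $\mu\!=\!(\mu_1,\ldots,\mu_{\ell})$ be a tuple of
elements of $H_c^*(Z^{\circ};\Q)$.
In each statement below, suppose that the two compact sixfolds carry real orientations
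with the same restriction to~$Z^{\circ}$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{Morse_it} {\rm({\it Wall-Crossing})}
If $\cX$ is a smoothing of~$Z$ and $-1\!<\!t_-\!<\!0\!<\!t_+\!<\!1$, then
$$\lr{\mu}_{g,B}^{X_{t_-}}=\lr{\mu}_{g,B}^{X_{t_+}}\,.$$
\item\label{conif_it} {\rm({\it Conifold Transition})}
If $X_t$ is a smooth real fiber of a smoothing of~$Z$ and $X$ is a small resolution of~$Z$, then
$$\lr{\mu}_{g,B}^{X_t}=\sum_{A\mapsto B}\lr{\mu}_{g,A}^X\,,$$
with only finitely many nonzero summands.
\item\label{flop_it} {\rm({\it Flop})}
If $X$ and $X'$ are small resolutions of~$Z$ and $A\!\mapsto\!B$, then
$$\lr{\mu}_{g,A}^X=\lr{\mu}_{g,A}^{X'}\,.$$
\end{enumerate}
\end{thm}

The last two statements are real counterparts of the theorems of Li and Ruan~\cite{LR}
on complex GW-invariants, which they obtained from a degeneration formula.
The first statement is a purely real phenomenon, since $X_{t_-}$ and~$X_{t_+}$ are
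deformation equivalent once the involutions are forgotten.
Our proof requires no degeneration formula.
We show that, for a generic choice of data, the curves being counted stay away from~$Z_{\sing}$.
The principle that passing through a three-dimensional node lowers the index
underlies~\cite{LR}.
It was used by Welschinger~\cite{Wel3} and Farajzadeh Tehrani~\cite{FT} to control
curves near a spherical component of the real locus.
In the real setting, the index may drop by as little as~1.
This suffices because only the single fiber~$Z$ needs to be controlled.

In real dimension~4, the wall-crossing terms were determined by Brugall\'e and Puignau
\cite{BP,Bru}; see also~\cite{Ding}.
Finashin and Kharlamov \cite{FK2,FK3} found combinations of genus~0 Welschinger invariants
of rational surfaces in which these terms cancel.
By Theorem~\ref{main_thm}, no such terms occur in real dimension~6.
Proposition~\ref{Wel_prp} shows that the same is the case for Welschinger's invariants
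\cite{Wel1,Wel2} of Fano threefolds, which allow real point constraints.
This has the following consequence.
The real locus of a smooth real cubic threefold has a unique one-sided component in~$\R\P^4$,
and its equation induces an orientation and a spin structure on this locus;
see Section~\ref{cubic_subs}.

\begin{thm}\label{cubic_thm}
Let $k\!\ge\!2$, $\ell\!\ge\!0$, and $d\!=\!k\!+\!2\ell$.
For every smooth real cubic threefold, Welschinger's signed count of real rational degree~$d$ curves
through $k$~real points on the one-sided component and $\ell$~conjugate pairs of points vanishes.
Some smooth real cubic threefold with connected real locus has a nonempty open set of such
configurations through which no real rational degree~$d$ curve passes.
\end{thm}

\begin{rmk}\label{scope_rmk}
Two features of real dimension~6 enter the proof of Theorem~\ref{main_thm}.
A node has positive discrepancy, which is not the case in real dimension~4.
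The expected dimension of a moduli space of curves does not depend on the genus,
which is not the case in any other dimension.
We make no claims about higher dimensions, or about descendant invariants beyond
Corollary~\ref{CY_crl}.
\end{rmk}

Section~\ref{nota_sec} fixes the notation and records the properties of virtual counts that we use.
The main estimate, Proposition~\ref{key_prp}, is obtained in Section~\ref{curves_sec}.
We deduce Theorem~\ref{main_thm} from it in Sections~\ref{smooth_subs} and~\ref{small_subs},
and then Theorem~\ref{CI_thm} and Corollary~\ref{CY_crl} in Section~\ref{CI_subs}.
Section~\ref{Wel_sec} concerns real point constraints and does not involve virtual classes.

\section{Notation and conventions}
\label{nota_sec}

All cohomology classes are assumed to be homogeneous, and $|\mu_i|$ denotes the degree of~$\mu_i$.
Real orientations pull back by equivariant maps, are not affected by adding
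trivial real bundle pairs, and are carried along paths of anti-invariant almost complex structures.
We use these identifications without further mention.

Let $Y$ be a sixfold, not necessarily compact, with an involution~$\phi$,
an almost complex structure~$J$ such that $\phi^*J\!=\!-J$, and a real orientation.
A map~$u$ from a nodal Riemann surface~$\Sigma$ with an anti-holomorphic involution~$\sigma$
is \textsf{real} if $u\!\circ\!\sigma\!=\!\phi\!\circ\!u$.
For $A\!\in\!H_2(Y;\Z)$, let $\ov\fM_{g,\ell}^{\phi}(Y,A;J)$ be the moduli space of stable real
$J$-holomorphic degree~$A$ maps from connected genus~$g$ surfaces with $\ell$~conjugate pairs
$(z_i^+,z_i^-)$ of marked points; all topological types of~$\sigma$ are included.
Its expected dimension is $\lr{c_1(Y),A}\!+\!2\ell$.
For a tuple~$\bff$ of smooth maps $f_i\!:M_i\!\lra\!Y$ from closed oriented manifolds, define
$$\ov\fM_g(Y,A;J,\bff)=\Big\{\big([u],(m_i)_i\big)\!\in\!
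\ov\fM_{g,\ell}^{\phi}(Y,A;J)\!\times\!\prod_{i=1}^{\ell}M_i\!:
u(z_i^+)\!=\!f_i(m_i)~\forall\,i\Big\}.$$
Let $\mu_i\!\in\!H_c^*(Y;\Q)$ be the Poincar\'e dual of~$f_i$.
The expected dimension of this space is~0 if
\begin{equation}\label{dim_e}
\lr{c_1(Y),A}=\sum_{i=1}^{\ell}\big(|\mu_i|\!-\!2\big).
\end{equation}

The virtual class constructions of \cite{LT,FO} involve~$J$ only near the images of the maps
in question.
The orientation of~\cite{GZ1} at a map~$u$ is determined by the pullback of
the real orientation by~$u$.
Whenever \eqref{dim_e} holds and $\ov\fM_g(Y,A;J,\bff)$ is compact,
they thus provide a virtual count $N_g(Y,A;J,\bff)\!\in\!\Q$ with the following standard properties.
\begin{enumerate}[label=(V\arabic*),leftmargin=*]
\item\label{V1_it} ({\it Normalization}):
if $Y$ is a compact real symplectic sixfold and $J$ is tame,
then $N_g(Y,A;J,\bff)$ is the real GW-invariant $\lr{\mu_1,\ldots,\mu_{\ell}}_{g,A}^Y$.
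\item\label{V2_it} ({\it Locality}):
if an invariant open subset $Y'\!\subset\!Y$ contains the images of~$\bff$ and
of all elements of $\ov\fM_g(Y,A;J,\bff)$, then $N_g(Y,A;J,\bff)$ is the sum of
$N_g(Y',A';J,\bff)$ over the preimages $A'\!\in\!H_2(Y';\Z)$ of~$A$.
\item\label{V3_it} ({\it Deformation}):
if $(J_t)_{t\in[a,b]}$ is a smooth path of anti-invariant almost complex structures and
the union of the spaces $\ov\fM_g(Y,A;J_t,\bff)$ over $[a,b]$ is compact,
then the counts for~$J_a$ and~$J_b$ are the same.
\end{enumerate}
Virtual counts are localized in the same way in~\cite{Zi} to compare complex GW-invariants.
The invariants in Theorem~\ref{main_thm} vanish unless~\eqref{dim_e} holds and
are linear in each~$\mu_i$.
By Thom's theorem, we can therefore assume that each~$\mu_i$ is the Poincar\'e dual of a map
$f_i\!:M_i\!\lra\!Z^{\circ}$ as above.

Let $(Z,J,\phi)$ be a real terminal sixfold.
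The canonical sheaf of a hypersurface is invertible.
The line bundle $\Lambda_{\C}^3TZ^{\circ}$ thus extends canonically over~$Z$;
we denote the Chern class of this extension by~$c_1(Z)$.
By adjunction, $c_1(\cX)|_Z\!=\!c_1(Z)$ for every smoothing~$\cX$.
A small resolution~$X$ has no exceptional divisors, and so $c_1(X)$ is the pullback of~$c_1(Z)$.
Since $X\!-\!Z^{\circ}$ is of real codimension~4 in~$X$,
the homomorphism $H_2(Z^{\circ};\Z)\!\lra\!H_2(X;\Z)$ is an isomorphism.

For a smoothing~$\cX$, the inclusion $Z\!\subset\!\cX$ is a homotopy equivalence, while
$\cX$ is obtained from~$X_t$ with $t\!\neq\!0$, up to homotopy, by attaching 4-cells~\cite{Mil}.
Both inclusions therefore induce isomorphisms on~$H_2$.
The $\Omega$-orthogonal complement of $\ker\nd\pi$ is a $\Phi$-invariant connection on
$\cX\!-\!Z_{\sing}$.
A horizontal lift of the real axis starting at a point of~$Z^{\circ}$ exists for a short time.
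It then continues over all of $(-1,1)$, because the other fibers are smooth and compact.
This defines the equivariant open embeddings
$$\iota_t\!:Z^{\circ}\lra X_t,\qquad t\in(-1,1),$$
with $X_0\!=\!Z$ and $\iota_0$ being the inclusion.
The map $(t,x)\!\mapsto\!\iota_t(x)$ identifies $(-1,1)\!\times\!Z^{\circ}$ with
an open subset of~$\pi^{-1}(\R)$.

\section{Curves in terminal sixfolds}
\label{curves_sec}

\subsection{Discrepancies}
\label{disc_subs}

Throughout this section, $(Z,J,\phi)$ is a real terminal sixfold.
Choose an invariant open neighborhood~$U$ of~$Z_{\sing}$ so that a neighborhood of~$\ov{U}$
is a disjoint union of hypersurfaces in open balls in~$\C^4$.
By the maximum principle, $\ov{U}$ contains no non-constant closed holomorphic curve.
Let $\cJ_Z$ be the space of smooth almost complex structures~$J'$ on~$Z^{\circ}$ such that
$\phi^*J'\!=\!-J'$ and $J'\!=\!J$ on $\ov{U}\!\cap\!Z^{\circ}$.

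By Hironaka's theorem, there is a $\phi$-equivariant resolution
$$\rho\!:\wt{Z}\lra Z$$
which is projective over~$U$, is an isomorphism over~$Z^{\circ}$, and is such that
$E\!\equiv\!\rho^{-1}(Z_{\sing})$ is a union of irreducible divisors~$E_j$.
Every $J'\!\in\!\cJ_Z$ extends to the closed sixfold~$\wt{Z}$ and is integrable near~$E$.
The assumption that the singularities are terminal means that
\begin{equation}\label{disc_e}
c_1(\wt{Z})=\rho^*c_1(Z)-\sum_ja_j\,\textnormal{PD}(E_j)
\qquad\hbox{with}\quad a_j\in\Z^+.
\end{equation}

By a \textsf{$J'$-curve}, we mean the image $C\!\not\subset\!E$ of a non-constant
$J'$-holomorphic map from a smooth closed connected Riemann surface to~$\wt{Z}$.
It has a simple parametrization $v\!:\Sigma_C\!\lra\!\wt{Z}$, unique up to isomorphism,
through which every such map with image~$C$ factors; see \cite[Section~2.5]{MS}.
We call~$C$ \textsf{invariant} if $\phi(C)\!=\!C$.
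In this case, $v$ is real with respect to a unique anti-holomorphic involution~$\sigma$
on~$\Sigma_C$.
Define
$$\wt{c}(C)=\lr{c_1(\wt{Z}),v_*[\Sigma_C]},\qquad
c(C)=\lr{\rho^*c_1(Z),v_*[\Sigma_C]}.$$
Both numbers are the same for~$C$ and~$\phi(C)$.
By~\eqref{disc_e} and the positivity of intersections,
\begin{equation}\label{drop_e}
c(C)\ge\wt{c}(C),\qquad
c(C)\ge\wt{c}(C)\!+\!1\quad\hbox{if}~~C\!\cap\!E\neq\emptyset.
\end{equation}

\subsection{Transversality}
\label{trans_subs}

We denote by $\cM^{\R}(J')$ and $\cM^{\C}(J')$ the spaces of invariant and non-invariant
$J'$-curves, respectively, of all genera and degrees.
We topologize them as moduli spaces of simple maps.

\begin{lmm}\label{reg_lmm}
There is a dense subset $\cJ_Z^{\reg}\!\subset\!\cJ_Z$ with the following property.
For every $J'\!\in\!\cJ_Z^{\reg}$, the spaces $\cM^{\R}(J')$ and $\cM^{\C}(J')$ are
countable disjoint unions of smooth manifolds, and
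$$\dim_C\cM^{\R}(J')=\wt{c}(C),\qquad \dim_C\cM^{\C}(J')=2\,\wt{c}(C).$$
In particular, $\wt{c}(C)\!\ge\!0$ for every $J'$-curve~$C$.
\end{lmm}

\begin{proof}
Simple maps have no automorphisms.
In complex dimension~3, the two stated numbers are the expected dimensions for every genus.
The Sard-Smale argument of \cite[Section~3.2]{MS} reduces the claim to the surjectivity
of the linearized operator with~$J'$ allowed to vary in~$\cJ_Z$.
We verify this surjectivity.

Let $v$ be the simple parametrization of a $J'$-curve~$C$ and $\eta\!\neq\!0$ be an element
of the cokernel of the linearized $\bar\partial$-operator at~$v$.
If $C$ is invariant, we restrict this operator to the real sections and take $\eta$ to be real.
The zeros of~$\eta$ are isolated.
Since $\ov{U}$ contains no closed curve, the open set $v^{-1}(Z\!-\!\ov{U})$ is nonempty.
The injective points of~$v$ are open and dense.
If $C$ is not invariant, then $v^{-1}(\phi(C))$ is at most countable; see \cite[Sections~2.4,2.5]{MS}.
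We can thus choose an injective point~$z$ of~$v$ such that
$$v(z)\in Z\!-\!\ov{U},\qquad \eta(z)\neq0,\qquad
\begin{cases}\sigma(z)\!\neq\!z,&\hbox{if $C$ is invariant};\\
v(z)\!\not\in\!\phi(C),&\hbox{otherwise}.\end{cases}$$
In both cases, $\phi(v(z))\!\neq\!v(z)$.

As in the proof of \cite[Proposition~3.2.1]{MS}, there is an infinitesimal deformation~$\dot{J}$
of~$J'$, supported in an arbitrarily small ball around~$v(z)$, such that
$$\int_{\Sigma_C}\big\langle\eta,\dot{J}\!\circ\!\nd v\!\circ\!\mathfrak j\big\rangle\neq0,$$
where $\mathfrak j$ is the complex structure of~$\Sigma_C$.
The deformation $\dot{J}\!-\!\phi^*\dot{J}$ is tangent to~$\cJ_Z$.
If $C$ is not invariant, the support of $\phi^*\dot{J}$ is disjoint from~$C$.
If $C$ is invariant, $-\phi^*\dot{J}$ contributes the same amount to the integral as~$\dot{J}$,
because $v$ and~$\eta$ are real.
In either case, $\eta$ does not annihilate the image of the universal linearized operator.
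\end{proof}

Fix $J'\!\in\!\cJ_Z^{\reg}$.
A \textsf{configuration type}~$\Gamma$ consists of finitely many connected components
$\cM_1,\ldots,\cM_p$ of $\cM^{\R}(J')\!\sqcup\!\cM^{\C}(J')$, not necessarily distinct,
together with an index $\alpha(i)\!\in\!\{1,\ldots,p\}$ and an exponent $e(i)\!\in\!\{0,1\}$
for each $i\!=\!1,\ldots,\ell$.
Let
$$\cC_{\Gamma}=\big\{(C_1,\ldots,C_p;w_1,\ldots,w_{\ell})\!:
C_{\alpha}\!\in\!\cM_{\alpha},~w_i\!\in\!\Sigma_{C_{\alpha(i)}}\big\}.$$
The points~$w_i$ are allowed to coincide, to be conjugate, and to be real.
Thus, $\cC_{\Gamma}$ is a fiber product of universal curves and is a smooth manifold of dimension
$\sum_{\alpha}\dim\cM_{\alpha}\!+\!2\ell$.
With $v_{\alpha}$ denoting the simple parametrization of~$C_{\alpha}$, define
$$\ev_{\Gamma}\!:\cC_{\Gamma}\lra\wt{Z}^{\ell},\qquad
\ev_{\Gamma}(C_1,\ldots,C_p;w_1,\ldots,w_{\ell})=
\big(\phi^{e(i)}(v_{\alpha(i)}(w_i))\big)_{i=1,\ldots,\ell}\,.$$
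We call a tuple~$\bff$ of constraints $f_i\!:M_i\!\lra\!Z^{\circ}$ \textsf{$J'$-generic}
if $f_1\!\times\!\ldots\!\times\!f_{\ell}$ is transverse to~$\ev_{\Gamma}$ for every~$\Gamma$.

\begin{lmm}\label{constr_lmm}
Every tuple of constraints in~$Z^{\circ}$ is homotopic in~$Z^{\circ}$ to a $J'$-generic one.
\end{lmm}

\begin{proof}
Choose finitely many compactly supported vector fields on~$Z^{\circ}$ which span the tangent spaces
along the images of all~$f_i$.
Composing their flows, we obtain diffeomorphisms~$\psi_{\xi}$ of~$Z^{\circ}$,
with $\xi$ in a small ball around the origin of a Euclidean space, such that the map
$$(\xi_i,m_i)_{i=1,\ldots,\ell}\longmapsto
\big(\psi_{\xi_i}(f_i(m_i))\big)_{i=1,\ldots,\ell}\in\wt{Z}^{\ell}$$
is a submersion.
There are countably many types~$\Gamma$.
By Sard's theorem, the tuple $(\psi_{\xi_i}\!\circ\!f_i)_i$ is thus $J'$-generic
for almost every $(\xi_1,\ldots,\xi_{\ell})$.
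\end{proof}

\subsection{The dimension count}
\label{count_subs}

We call a continuous map~$u$ from a nodal Riemann surface to~$Z$ \textsf{$J'$-holomorphic}
if it is $J'$-holomorphic on $u^{-1}(Z^{\circ})$ and holomorphic on $u^{-1}(U)$.
The map in the next statement need not be stable.

\begin{prp}\label{key_prp}
Let $J'\!\in\!\cJ_Z^{\reg}$ and $\bff$ be a $J'$-generic tuple with Poincar\'e duals
$\mu_1,\ldots,\mu_{\ell}$.
Suppose $u\!:\Sigma\!\lra\!Z$ is a non-constant real $J'$-holomorphic map from a closed connected
nodal surface.
If the image of~$u$ meets every $f_i(M_i)$ and also meets~$Z_{\sing}$, then
\begin{equation}\label{key_e}
\big\langle c_1(Z),u_*[\Sigma]\big\rangle\ge1+\sum_{i=1}^{\ell}\big(|\mu_i|\!-\!2\big).
\end{equation}
\end{prp}

\begin{proof}
Let $\Sigma'$ be the normalization of an irreducible component of~$\Sigma$ on which $u$ is not constant.
Since $u$ is holomorphic over~$U$, only finitely many points of~$\Sigma'$ are mapped to~$Z_{\sing}$.
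Since $\rho$ is projective over~$U$, $u|_{\Sigma'}$ lifts to a $J'$-holomorphic map to~$\wt{Z}$.
The image of this lift is a $J'$-curve.
Let $\cS$ be the finite set of distinct $J'$-curves obtained in this way.
Since $u$ is real, $\phi$ preserves~$\cS$.
Since $\Sigma$ is connected and $u$ is not constant,
\begin{equation}\label{image_e}
u(\Sigma)=\bigcup_{C\in\cS}\rho(C).
\end{equation}
In particular, some element of~$\cS$ meets~$E$.

Let $m_C\!\in\!\Z^+$ be the total degree with which the lifts cover~$C$.
By Lemma~\ref{reg_lmm} and~\eqref{drop_e}, $c(C)\!\ge\!0$ for all $C\!\in\!\cS$.
Along with~\eqref{drop_e}, this gives
\begin{equation}\label{key_e3}
\big\langle c_1(Z),u_*[\Sigma]\big\rangle=\sum_{C\in\cS}m_C\,c(C)
\ge\sum_{C\in\cS}c(C)\ge1+\sum_{C\in\cS}\wt{c}(C).
\end{equation}

Choose representatives $C_1,\ldots,C_p$ for the $\phi$-orbits in~$\cS$ and let $\cM_{\alpha}$
be the component of $\cM^{\R}(J')\!\sqcup\!\cM^{\C}(J')$ containing~$C_{\alpha}$.
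An invariant curve forms an orbit by itself, while every other orbit consists of two curves.
By Lemma~\ref{reg_lmm},
\begin{equation}\label{key_e5}
\sum_{\alpha=1}^p\dim\cM_{\alpha}=\sum_{C\in\cS}\wt{c}(C).
\end{equation}
By~\eqref{image_e}, each $f_i(M_i)$ meets $\phi^{e(i)}(C_{\alpha(i)})$ for some $\alpha(i)$ and~$e(i)$.
For the resulting configuration type~$\Gamma$, the images of the transverse maps
$\ev_{\Gamma}$ and $f_1\!\times\!\ldots\!\times\!f_{\ell}$ intersect.
Therefore,
\begin{equation}\label{key_e7}
\sum_{\alpha=1}^p\dim\cM_{\alpha}+2\ell=\dim\cC_{\Gamma}\ge\sum_{i=1}^{\ell}|\mu_i|.
\end{equation}
Combining \eqref{key_e3}-\eqref{key_e7}, we obtain~\eqref{key_e}.
\end{proof}

\section{Comparison of invariants}
\label{comp_sec}

Let $Z$, $g$, $B$, and $\mu$ be as in Theorem~\ref{main_thm}.
As noted in Section~\ref{nota_sec}, we can assume that
\begin{equation}\label{dimB_e}
\lr{c_1(Z),B}=\sum_{i=1}^{\ell}\big(|\mu_i|\!-\!2\big).
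\end{equation}
We fix $J'\!\in\!\cJ_Z^{\reg}$ which is $C^0$-close to~$J$;
the required closeness depends only on the desingularizations being compared.
We then fix a $J'$-generic tuple~$\bff$ Poincar\'e dual to~$\mu$.
Since $B\!\neq\!0$, a map to~$Z$ of degree~$B$ is not constant.
By Proposition~\ref{key_prp} and~\eqref{dimB_e},
\begin{equation}\label{avoid_e}
\parbox{4.2in}{every real $J'$-holomorphic degree~$B$ map to~$Z$ from a closed connected
nodal surface which meets all constraints~$f_i$ has image in~$Z^{\circ}$.}
\end{equation}
For $A\!\mapsto\!B$, let $\ov\fM_A\!=\!\ov\fM_g(Z^{\circ},A;J',\bff)$.
If this space is compact, we denote by~$N_A$ its virtual count with respect to
the common real orientation on~$Z^{\circ}$.
Neither $\ov\fM_A$ nor~$N_A$ involves a desingularization of~$Z$.

\subsection{Smoothings}
\label{smooth_subs}

\begin{prp}\label{smooth_prp}
If $Z$ admits a smoothing~$\cX$, the spaces $\ov\fM_A$ with $A\!\mapsto\!B$ are compact
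and all but finitely many of them are empty.
If $t\!\in\!(-1,1)\!-\!\{0\}$ and $X_t$ carries a real orientation restricting to the given one
on~$Z^{\circ}$, then
\begin{equation}\label{smooth_e}
\lr{\mu}_{g,B}^{X_t}=\sum_{A\mapsto B}N_A\,.
\end{equation}
\end{prp}

\begin{proof}
We first extend $J'$ over~$\cX$.
The endomorphism $\Psi\!=\!(\id\!-\!J'J)/2$ of~$TZ^{\circ}$ commutes with~$\nd\phi$,
is close to the identity, is the identity over $U\!\cap\!Z^{\circ}$,
and satisfies $J'\Psi\!=\!\Psi J$.
Extend $\Psi\!-\!\id$ to a $C^0$-small, compactly supported, $\Phi$-invariant section~$\Theta$ of
$$\textnormal{Hom}_{\R}(T\cX,\ker\nd\pi)\lra\cX\!-\!Z_{\sing}.$$
Define
$$J_{\cX}'=(\id\!+\!\Theta)\,J_{\cX}\,(\id\!+\!\Theta)^{-1}.$$
This almost complex structure is $\Omega$-tame and $\Phi$-anti-invariant,
agrees with~$J_{\cX}$ near~$Z_{\sing}$, and restricts to~$J'$ on~$Z^{\circ}$.
Since $\nd\pi\!\circ\!\Theta\!=\!0$, the map~$\pi$ is $J_{\cX}'$-holomorphic.

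Let $\fM$ be the space of tuples $(s,[u],(m_i)_i)$, where $s\!\in\![-1/2,1/2]$, $m_i\!\in\!M_i$,
and $u$ is a stable real $J_{\cX}'$-holomorphic genus~$g$ degree~$B$ map to~$\cX$ such that
$$\textnormal{Im}\,u\subset X_s\qquad\hbox{and}\qquad
u(z_i^+)=\iota_s\big(f_i(m_i)\big)\quad\forall\,i\!=\!1,\ldots,\ell.$$
By Gromov's compactness theorem in the smooth manifold~$\cX$, the space~$\fM$ is compact.
The condition $\textnormal{Im}\,u\!\subset\!\iota_s(Z^{\circ})$ is open on~$\fM$,
because the union of the sets $\iota_s(Z^{\circ})$ is open in~$\pi^{-1}(\R)$.
By~\eqref{avoid_e}, this condition holds whenever $s\!=\!0$.
There is thus $\delta\!\in\!(0,1/2)$ so that it holds whenever $|s|\!\le\!\delta$.

Let $J_s'\!=\!\iota_s^*J_{\cX}'$.
This is a smooth path of anti-invariant almost complex structures on~$Z^{\circ}$ with $J_0'\!=\!J'$.
Composition with~$\iota_s^{-1}$ identifies the compact subspace $\{|s|\!\le\!\delta\}$ of~$\fM$ with
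\begin{equation}\label{family_e}
\bigsqcup_{A\mapsto B}~\bigcup_{|s|\le\delta}\{s\}\!\times\!\ov\fM_g(Z^{\circ},A;J_s',\bff).
\end{equation}
The degree $A\!\in\!H_2(Z^{\circ};\Z)$ is locally constant on this space.
The part corresponding to each~$A$ is therefore compact, and only finitely many parts are nonempty.
This establishes the first claim.

Let $s\!=\!\pm\delta$ have the same sign as~$t$.
The fibers over the segment between~$s$ and~$t$ are smooth,
and so $X_s$ and~$X_t$ have the same real GW-invariants.
By \ref{V1_it}, \ref{V2_it}, and \ref{V3_it} applied to~\eqref{family_e},
$$\lr{\mu}_{g,B}^{X_s}=N_g\big(X_s,B;J_{\cX}',\iota_s\!\circ\!\bff\big)
=\sum_{A\mapsto B}N_g(Z^{\circ},A;J_s',\bff)=\sum_{A\mapsto B}N_A\,.$$
This establishes~\eqref{smooth_e}.
\end{proof}

\subsection{Small resolutions}
\label{small_subs}

\begin{prp}\label{small_prp}
Suppose $X$ is a small resolution of~$Z$ with a real orientation restricting to the given one
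on~$Z^{\circ}$.
If $A\!\mapsto\!B$, then $\ov\fM_A$ is compact and $\lr{\mu}_{g,A}^X\!=\!N_A$.
\end{prp}

\begin{proof}
Since $J'$ equals~$J$ near~$Z_{\sing}$ and is $C^0$-close to~$J$,
it extends to a tame anti-invariant almost complex structure on~$X$.
The composition of an element of $\ov\fM_g(X,A;J',\bff)$ with the map $X\!\lra\!Z$ is
a real $J'$-holomorphic degree~$B$ map meeting all constraints.
By~\eqref{avoid_e}, its image lies in~$Z^{\circ}$.
Since $H_2(Z^{\circ};\Z)\!=\!H_2(X;\Z)$, it follows that
$$\ov\fM_g(X,A;J',\bff)=\ov\fM_A\,.$$
The left-hand side is compact.
The last claim now follows from \ref{V1_it} and~\ref{V2_it}.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
The right-hand side of~\eqref{smooth_e} does not depend on~$t$; this gives~\ref{Morse_it}.
Propositions~\ref{smooth_prp} and~\ref{small_prp} together give~\ref{conif_it}.
Proposition~\ref{small_prp} applied to~$X$ and~$X'$, with the same~$J'$ and~$\bff$,
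gives~\ref{flop_it}.
\end{proof}

\subsection{Complete intersections}
\label{CI_subs}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{CI_thm}}}]
A real GW-invariant with an insertion of degree~0 vanishes by the {\it String} property
of \cite[Section~4.2]{GZ2}.
We can thus assume that $|\mu_i|\!>\!0$ for all~$i$.
Fix a K\"ahler form on~$P$ which is reversed by the real structure.

Let $s\!=\!(s_1,\ldots,s_r)$ and $s'\!=\!(s_1',\ldots,s_r')$ be transverse real sections of~$\cV$.
For each $j\!=\!1,\ldots,r$, consider the condition that the fourfold
$$Y_j\equiv\big\{s_1'\!=\!\ldots\!=\!s_{j-1}'\!=\!s_{j+1}\!=\!\ldots\!=\!s_r\!=\!0\big\}\subset P$$
be cut out transversely and that $s_j$ and~$s_j'$ span a Lefschetz pencil on~$Y_j$
of which they are smooth members.
Since the bundles~$L_j$ are very ample, each of these conditions defines a nonempty Zariski open
set of pairs of complex sections.
They therefore all hold after a small real perturbation of~$(s,s')$.
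Such a perturbation does not change the invariants.
It is thus sufficient to compare the two ends of each path
$$s_{\tau}=\big(s_1',\ldots,s_{j-1}',(1\!-\!\tau)s_j\!+\!\tau s_j',s_{j+1},\ldots,s_r\big),
\qquad\tau\in[0,1].$$

The threefold $X_{s_{\tau}}$ is smooth for all but finitely many~$\tau$, and
its invariants are constant between consecutive exceptional values.
If $\tau_0$ is an exceptional value, then $Z\!\equiv\!X_{s_{\tau_0}}$ has a single node.
For a small $\epsilon\!>\!0$,
$$\cX\equiv\big\{(x,t)\!\in\!P\!\times\!\D\!:s_{\tau_0+\epsilon t}(x)\!=\!0\big\}$$
is a smoothing of~$Z$.
The sequences~\eqref{CIses_e} form an exact sequence of real bundle pairs
$$0\lra\ker\nd\pi\lra TP\lra\cV\lra0$$
over all of $\cX\!-\!Z_{\sing}$.
The real orientations on the fibers~$X_t$ with $t\!>\!0$ and $t\!<\!0$ are therefore restrictions
of a single real orientation on $\ker\nd\pi$.
In particular, they restrict to the same real orientation on~$Z^{\circ}$.

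Since $|\mu_i|\!>\!0$, the pullback of~$\mu_i$ to~$\cX$ comes from a class relative to
a small ball around the node.
Restricting this relative class to~$Z$, we obtain an element of $H_c^*(Z^{\circ};\Q)$
whose extension by zero to each~$X_t$ is~$\mu_i|_{X_t}$.
By Theorem~\ref{main_thm}\ref{Morse_it}, the invariants on the two sides of~$\tau_0$ are the same.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{CY_crl}}}]
Let $P\!=\!\P^{r+3}$ with the standard conjugation and
$\cV\!=\!\cO(a_1)\!\oplus\!\ldots\!\oplus\!\cO(a_r)$.
In all three cases, $a_1\!+\!\ldots\!+\!a_r\!=\!r\!+\!4$, and so
the top exterior power of $TP\!\oplus\!\cV^{\perp}$ is a trivial real bundle pair.
Let $x$ be the generator of $H^1(\R\P^{r+3};\Z_2)$.
The total Stiefel-Whitney class of the real part of $TP\!\oplus\!\cV^{\perp}$ is
$(1\!+\!x)^4$ in the first two cases and $(1\!+\!x)^8$ in the last.
This real part is thus spin, and $TP\!\oplus\!\cV^{\perp}$ admits a real orientation with $L$ trivial.
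We fix one.
By Theorem~\ref{CI_thm}, the invariants without insertions do not depend on the equations.

The moduli spaces with $\ell$~conjugate pairs of marked points are of expected dimension~$2\ell$,
and $H^1(X_s;\Q)\!=\!0$.
By the {\it Grading} and {\it String} properties of \cite[Section~4.2]{GZ2},
a descendant invariant thus vanishes unless each of its insertions is a multiple of
$\tau_1(1)$ or~$\tau_0(H)$, where $H$ is the hyperplane class.
The {\it Dilaton} and {\it Divisor} properties in the same section express every such invariant
as a universal multiple of the invariant without insertions.
This establishes the first claim.

If $\mathbf a\!=\!(2,2,2,2)$, we can take one of the quadratic forms to be positive definite.
The threefold~$X_s$ then has no real points.
A real curve in~$X_s$ meets a generic real hyperplane in conjugate pairs of points and
so is of even degree.
The odd-degree moduli spaces are thus empty.
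\end{proof}

\section{Real point constraints}
\label{Wel_sec}

\subsection{Welschinger's invariants}
\label{Wel_subs}

Let $X$ be a smooth real Fano threefold with an orientation and a spin structure on~$X^{\phi}$.
Suppose $k\!\ge\!1$, $\ell\!\ge\!0$, $m\!=\!k\!+\!2\ell$, and $\lr{c_1(X),B}\!=\!2m$.
Welschinger \cite{Wel1,Wel2} assigns a sign to each real rational degree~$B$ curve which
passes through $k$~real points and $\ell$~conjugate pairs of points and is a regular point of
the associated evaluation map; see also~\cite{Sol}.
This sign is determined by the linearized $\bar\partial$-operator of the marked curve and
by the orientation and spin structure along its real part.
It is locally constant in families of regular curves.
For generic data, the sum of the signs depends only on~$B$ and on the components of~$X^{\phi}$
containing the real points $x_1,\ldots,x_k$.
We denote this sum by $W_B(X;x_1,\ldots,x_k)$.

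\begin{prp}\label{Wel_prp}
Suppose a smoothing $\pi\!:\cX\!\lra\!\D$ of~$Z$ is a projective holomorphic family
and $-K_{\cX}$ is ample on its fibers.
Fix an orientation and a spin structure on the real part of $\ker\nd\pi$ over
$\cX^{\Phi}\!-\!Z_{\sing}$.
For distinct real points $x_1,\ldots,x_k\!\in\!Z^{\circ}$, the number
\begin{equation}\label{Wel_e}
W_B\big(X_t;\iota_t(x_1),\ldots,\iota_t(x_k)\big)
\end{equation}
is the same for $t\!>\!0$ and $t\!<\!0$.
If the points~$x_j$ do not all lie in one component of $(Z^{\circ})^{\phi}$, this number is~0.
In this case, $X_t$ with $|t|$ small has a nonempty open set of configurations
of $k$~real points and $\ell$~conjugate pairs through which no real rational degree~$B$ curve passes.
\end{prp}

\begin{proof}
The irreducible rational curves $C\!\subset\!Z$ with $c(C)\!\le\!2m$ form a bounded family,
because $-K_Z$ is ample.
We identify them with their proper transforms in a projective resolution~$\wt{Z}$ as in
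Section~\ref{disc_subs}.
Every nonempty open set of real configurations in~$Z^{\circ}$ is Zariski dense in~$Z^m$.
After moving the points~$x_j$ slightly, we can thus complete them by $\ell$~conjugate pairs to
a configuration~$\mathbf x$ which is general with respect to this family.

Suppose such a curve~$C$ contains $r_C\!\ge\!1$ points of~$\mathbf x$.
It is then free and moves in a family of complex dimension~$\wt{c}(C)$;
see \cite[Section~II.3]{Kol1}.
The corresponding family of $r_C$-marked curves dominates~$\wt{Z}^{r_C}$, and so
$$\wt{c}(C)\ge2r_C\,.$$
The inequality is strict if $C$ is singular at one of these points,
since the corresponding marked point is then confined to a finite set.
If $r_C\!=\!0$, then $c(C)\!>\!0$ by ampleness.

Let $u$ be a stable genus~0 degree~$B$ map to~$Z$ whose image contains~$\mathbf x$.
Denote by $\cS$ the set of irreducible components of its image and by~$m_C$ their multiplicities.
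By~\eqref{drop_e} and the previous paragraph,
$$2m=\sum_{C\in\cS}m_C\,c(C)\ge\sum_{C\in\cS}2r_C\ge2m.$$
Thus, every point of~$\mathbf x$ lies on precisely one $C\!\in\!\cS$, and each $C\!\in\!\cS$
satisfies
$$m_C=1,\qquad r_C\ge1,\qquad c(C)=\wt{c}(C)=2r_C\,.$$
In particular, $C$ is disjoint from~$Z_{\sing}$ and is smooth at the points of~$\mathbf x$.
Only finitely many such curves pass through each subset of~$\mathbf x$.
The curves through disjoint subsets are disjoint, because a general member of a family
of free curves misses any given curve \cite[Proposition~II.3.7]{Kol1}.
Since the image of~$u$ is connected, $\cS$ has a single element.
We conclude that $u$ is a simple map from~$\P^1$ to~$Z^{\circ}$.
By generic smoothness, it is a regular point of the evaluation map.

By Gromov's compactness theorem in~$\cX$ and the Implicit Function Theorem,
the stable genus~0 degree~$B$ maps to~$X_t$ through~$\iota_t(\mathbf x)$ with $|t|$ small
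are the unique deformations of these finitely many maps~$u$.
They are all regular and have smooth domains.
The real ones among them thus compute~\eqref{Wel_e}.
By uniqueness, the deformation of~$u$ is real if and only if $u$ is real.
Its sign does not depend on~$t$, because the deformation stays in $\cX\!-\!Z_{\sing}$.
This establishes the first claim.

If $u$ is real, the unique preimage of each~$x_j$ is a real point of the domain.
The points $x_1,\ldots,x_k$ then lie in the connected subset $u(\R\P^1)$ of~$(Z^{\circ})^{\phi}$.
If they do not all lie in one component, none of the maps~$u$ is real.
The same then holds for the curves through~$\iota_t(\mathbf x)$ and through all nearby
real configurations.
This establishes the remaining claims.
\end{proof}

\subsection{Cubic threefolds}
\label{cubic_subs}

Let $\lambda\!\lra\!\R\P^4$ be the real part of~$\cO(1)$.
Fix an orientation and a spin structure on~$4\lambda$; they exist because $w(4\lambda)\!=\!1\!+\!x^4$.
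Let $F$ be a real cubic form defining a smooth threefold $X_F\!\subset\!\P^4$.
The Euler sequence and~\eqref{CIses_e} determine a stable isomorphism of the tangent bundle
of~$X_F^{\phi}$ with~$4\lambda$ and thus an orientation and a spin structure on~$X_F^{\phi}$.
In a family of cubics, they extend over the smooth real points of the singular members.

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{cubic_thm}}}]
Denote by $W(F)$ the degree~$d$ invariant of~$X_F$ with all $k$ real points on
the one-sided component.
We first show that $W(F)$ does not depend on~$F$.
As in the proof of Theorem~\ref{CI_thm}, it is enough to compare the two sides of
a nodal member~$Z$ of a real Lefschetz pencil.
A general real tangent line to~$Z$ misses the node and is simply tangent.
Moving it slightly, we obtain a real line which is transverse to~$Z$ and contains
exactly one real point~$x_0$ of~$Z$.
For small~$|t|$, this line contains exactly one real point of~$X_t$, and this point is close to~$x_0$.
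Every real line meets the one-sided component.
Thus, $\iota_t(x_0)$ lies on the one-sided component for both signs of~$t$.
Applying Proposition~\ref{Wel_prp} with $x_1,\ldots,x_k$ close to~$x_0$,
we conclude that $W(F)$ does not change across the wall.

It remains to consider a single cubic.
Let
$$q=z_1^2-z_2^2-z_3^2-z_4^2$$
and $h(z_1,\ldots,z_4)$ be a generic real cubic form close to~$z_1^3$.
The curve $\{q\!=\!h\!=\!0\}$ in~$\P^3$ is then smooth and has no real points.
For small $\epsilon\!>\!0$, the cubics
$$X_t=\big\{z_0q\!+\!h=\epsilon tz_0^3\big\}\subset\P^4,\qquad t\in\D,$$
form a smoothing of $Z\!=\!X_0$, whose only singular point is the node $[1,0,0,0,0]$.
The projection from this node identifies $(Z^{\circ})^{\phi}$ with the complement of
the sphere $\{q\!=\!0\}$ in~$\R\P^3$.
Thus, $(Z^{\circ})^{\phi}$ has two components.
Each of them accumulates at the node, since $z_0\!=\!-h/q$ is unbounded on both sides of this sphere.
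For $t\!<\!0$, the real quadric $\{q\!=\!\epsilon t\}$ is connected.
It joins the two components, and so $X_t^{\phi}$ is connected.

Since $k\!\ge\!2$, we can place $x_1$ and~$x_2$ in different components of~$(Z^{\circ})^{\phi}$.
By Proposition~\ref{Wel_prp}, $X_t$ with $t\!<\!0$ small has a nonempty open set of configurations
through which no real rational degree~$d$ curve passes.
This establishes the second claim and shows that $W(F)\!=\!0$ for this cubic.
Since $W(F)$ does not depend on~$F$, the first claim follows as well.
\end{proof}

\end{document}
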